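\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\SO}{\mathrm{SO}}

\title[Profinite Rigidity in Odd Dimensions]{Fitting Ideals and Profinite Rigidity of Odd-Dimensional Hyperbolic Manifolds}
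\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Xu \cite{Xu} showed that lattices in $\mathrm{PSL}_2(\C)$ are distinguished from one another by their profinite completions. We extend the cocompact case to cubulated lattices in every odd dimension. If $\Gamma<\Isom(\mathbb H^n)$ is such a lattice, with $n\geq3$ odd, and $\Lambda$ is any cubulated hyperbolic group, then every isomorphism $\widehat\Lambda\cong\widehat\Gamma$ comes from an isomorphism $\Lambda\cong\Gamma$, up to an inner automorphism. The starting point is the passage from finite levels to Fitting ideals over a non-Noetherian completed group algebra, as in Popescu--Yin \cite{PY}. In Appendix B we deduce that closed hyperbolic manifolds of odd dimension with cubulated fundamental group, including all standard arithmetic ones, are distinguished from one another by the finite quotients of their fundamental groups.
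\end{abstract}

\maketitle
\tableofcontents

\section{Preliminaries}

We first assemble the tools. The theorem of Xu and our extension of it, Theorem \ref{main}, are stated in \S\ref{goal}.

\subsection{Profinite Completions}
A \emph{form} of a profinite group $\cG$ is a finitely generated subgroup $G$ for which $\widehat G\to\cG$ is an isomorphism. If $U\leq\cG$ is open, then $G_U:=G\cap U$ is a form of $U$. As $\cG=UG$, an element of $U$ which is $\cG$-conjugate into $G$ is $U$-conjugate into $G_U$. We write $H_G$ for $H_1(G;\Z)$ modulo torsion, and $[g]\in\widehat{H_G}$ for the class of $g\in\cG$. A representation is \emph{finite} if its image is finite.

The letter $\cO$ denotes the ring of integers of a finite extension of some $\Q_p$. A representation of $G$ over $\cO$ extends continuously to $\cG$. Every finitely generated subring of $\C$ embeds in some $\cO$ \cite{Cas}, so we have the following.

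\begin{lemma}\label{characters}
Two complex representations of $G$ whose characters agree on a subset of $G$ dense in $\cG$ have the same character.
\end{lemma}

\begin{definition}
A subgroup $D\leq G$ is \emph{rationally dense} if $D\cap G'$ spans $H_1(G';\Q)$ for every subgroup $G'\leq G$ of finite index.
\end{definition}

It suffices to check this for a cofinal family of $G'$. The property passes to quotients and to subgroups of finite index. If $D$ lies in two forms of $\cG$, it is rationally dense in both or in neither. If $D$ is rationally dense and $I\subset\Q G$ is the augmentation ideal, then $D-1$ spans $I/I^2$, and hence
\begin{equation}\label{nakayama}
\Q G=\Q D+I^k\qquad\text{for all }k.
\end{equation}

\subsection{Cubulated Hyperbolic Groups}
We call a group \emph{cubulated} if it is word-hyperbolic and acts properly and cocompactly on a CAT(0) cube complex. Such a group $G$ is virtually compact special \cite{Ag2}, and it has the following properties.
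\begin{itemize}
\item[(C1)] $G$ is residually finite. It has a torsion-free subgroup of finite index which is residually finite rationally solvable (RFRS) and is a virtual retract of a right-angled Coxeter group. Every quasiconvex subgroup of $G$ has a subgroup of finite index which is a virtual retract \cite{HW,Ag1}.
\item[(C2)] $G$ is good: $H^*(\widehat G;M)\cong H^*(G;M)$ for every finite module $M$ \cite{Sch,MZ}.
\item[(C3)] $G$ is conjugacy separable, and $C_{\widehat G}(g)$ is the closure of $C_G(g)$ for all $g\in G$ \cite{Min,MZ}.
\item[(C4)] Let $G$ be torsion-free, and let $b_1,\dots,b_k\neq1$ be elements no two of which have conjugate non-trivial powers. There are $m_0$ and $C$ such that the following hold whenever the $m_i$ are positive multiples of $m_0$ and $K$ is the normal closure of the $b_i^{m_i}$.
\begin{itemize}
\item[(a)] $G/K$ is cubulated.
\item[(b)] A geodesic from $1$ to a non-trivial element of $K$ passes within $C$ of both $h$ and $hb_i^{m_i}$, for some $i$ and some $h\in G$.
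\end{itemize}
\end{itemize}
Part (a) of (C4) is the malnormal special quotient theorem \cite{Wise,AGM2}. Part (b) is Greendlinger's lemma for long fillings; see \cite[Lemma 4.1]{AGM1} and \cite[Lemma 5.16]{DGO}. Recall also that a torsion-free hyperbolic group has a finite classifying space, and that the centralizers of its non-trivial elements are cyclic and malnormal.

In the next two lemmas $G$ is torsion-free and cubulated, with $b_1(G)\geq2$.

\begin{lemma}\label{triangle}
Let $x,y,z\in\widehat G$ each be conjugate into $G$, and let them act on $\widehat G/G$.
\begin{enumerate}
\item If $[x],[y]$ are linearly independent, then $x$ and $y$ have at most one common fixed point. In particular, $G$ is its own normalizer in $\widehat G$.
\item If $[x],[y],[z]$ are linearly independent and each pair among $x,y,z$ has a common fixed point, then these three points coincide.
\end{enumerate}
\end{lemma}
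\begin{proof}
By (C3), the fixed set of $x\neq1$ is one orbit of $\{x_0^\alpha:\alpha\in\widehat\Z\}$. Here $x_0$ is a root of $x$ which is conjugate into $G$ and fixes this set pointwise. Define $y_0,z_0$ similarly. In (2), going around the three points gives a relation
$$\alpha[x_0]+\beta[y_0]+\gamma[z_0]\in H_G,$$
where $x_0^\alpha,y_0^\beta,z_0^\gamma$ carry each point to the next. As $\widehat\Z/\Z$ is torsion-free, $\alpha,\beta,\gamma$ are integers, so the points coincide. Part (1) is the same argument with two terms.
\end{proof}

\begin{lemma}\label{faithful}
If $z\in\widehat G$ acts trivially on $H_1(G_N;\Q)$ for every open normal subgroup $N$, then $z=1$.
\end{lemma}
\begin{proof}
Let $1\neq\gamma\in G$, and suppose that $z\notin N\overline{C_G(\gamma)}$ for some $N$. Choose $z_0\in G\cap Nz$ and a power $1\neq\beta\in G_N$ of $\gamma$. By malnormality, $\beta$ and $z_0\beta z_0^{-1}$ have no conjugate non-trivial powers in $G_N$. By (C4), $G_N$ has a cubulated quotient in which $z_0\beta z_0^{-1}$ has finite order and $\beta$ has infinite order. Apply (C1) to this quotient. We obtain an open normal subgroup $N'$ of $\widehat G$ and a continuous homomorphism $N'\to\widehat\Z$ which is non-zero on a power of $\beta$ and zero on its conjugate by $z$. This contradicts the hypothesis.

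Hence $z\in\overline{C_G(\gamma)}$ for every $\gamma\neq1$. Two elements $\gamma$ with independent classes give $z=1$.
\end{proof}

\subsection{Fitting Ideals and Projective Limits}
Let $G$ be torsion-free and cubulated, and put $H=H_G$. Consider the rings
$$R=\cO[H],\qquad R_k=(\cO/p^k)[\widehat H/k!\widehat H],\qquad \widehat R=\cO[[\widehat H]]=\varprojlim_k R_k,$$
on which $G$ acts through $H$. We write $\Fitt$ for the $0$-th Fitting ideal. The next statement adapts to $\widehat R$ the principle of \cite{GK} and \cite[Theorem 5.1]{PY}, that Fitting ideals over a compact group algebra can be computed at finite levels. The case we need has a short proof.

\begin{proposition}\label{fitting}
Let $\varrho$ be a continuous representation of $\widehat G$ over $\cO$, and put $X^i=\varprojlim_kH^i(\widehat G;\varrho\otimes R_k)$. Then
$$\Fitt_R\big(H^i(G;\varrho\otimes R)\big)\,\widehat R=\varprojlim_k\Fitt_{R_k}(X^i\otimes_{\widehat R}R_k).$$
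In particular, this ideal depends only on $\widehat G$ and $\varrho$, and not on the cubulated form $G$.
\end{proposition}
\begin{proof}
The ring $\widehat R$ is the product of the completions of the Noetherian ring $R$ at its maximal ideals containing $p$. So it is flat over $R$. Compute cohomology with a finite free resolution. Flatness, exactness of projective limits of finite groups, and (C2) give
$$H^i(G;\varrho\otimes R)\otimes_R\widehat R=H^i(G;\varrho\otimes\widehat R)=\varprojlim_kH^i(G;\varrho\otimes R_k)=X^i.$$
By base change, the left side of the statement is $\Fitt_{\widehat R}(X^i)$, whose image in $R_k$ is $\Fitt_{R_k}(X^i\otimes R_k)$. It is finitely generated, hence compact, and so it is the limit of these images.
\end{proof}

For a complex representation $\varrho$, let $\Delta^i_G(\varrho)\in\C[H]$ be a greatest common divisor of $\Fitt H^i(G;\varrho\otimes\C[H])$. If none of these vanishes, put
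$$\tau_G(\varrho)=\prod_i\Delta_G^i(\varrho)^{(-1)^i}.$$
The symbol $\doteq$ means equality up to a unit of $\C[H]$. With the appropriate sign convention, $\tau_G(\varrho)$ is, up to $\doteq$, the Reidemeister torsion of the cochain complex with coefficients $\varrho\otimes\C(H)$ \cite[Theorem 4.7]{Tur}.

\subsection{Tools from Harmonic Analysis}
Let $n=2r+1\geq3$, and let $\Gamma<\SO_0(n,1)$ be a torsion-free cocompact lattice. An element $\gamma\neq1$ has a length $\ell_\gamma$ and a holonomy $m_\gamma\in\SO(2r)$, and it is the $n_\gamma$-th power of a primitive element.

Fix an integer $j>r$. Let $V$ be the irreducible representation of $\SO_{n+1}(\C)$ of highest weight $(j,\dots,j)$, also viewed as a representation of $\Gamma$. For $0\leq k\leq r$, take the irreducible representation of $\SO(2r)$ of highest weight $(j+1,\dots,j+1,j,\dots,j)$, with $k$ entries $j+1$. Let $\eta_k$ be its sum with its conjugate by a reflection.

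\begin{theorem}[see \cite{BW,Mu,MP}]\label{analytic}
For every finite-dimensional unitary representation $u$ of $\Gamma$, we have $H^*(\Gamma;V\otimes u)=0$. The logarithm of the modulus of the Reidemeister torsion of $V\otimes u$ equals $c\dim u+\sum a(\gamma)\tr u(\gamma)$. The sum runs over the non-trivial conjugacy classes and converges absolutely, and
$$a(\gamma)=\frac{c'}{n_\gamma\det(1-e^{-\ell_\gamma}m_\gamma)}\sum_{k=0}^r(-1)^ke^{-(j+2r-k)\ell_\gamma}\tr\eta_k(m_\gamma).$$
The constants $c$ and $c'\neq0$ do not depend on $u$ or $\gamma$.
\end{theorem}
\begin{proof}
We indicate how this form follows from the references. The vanishing is \cite[VII.6.7]{BW}, and Reidemeister torsion equals analytic torsion by \cite{Mu}. The orbital integrals in the Selberg trace formula for the weighted heat trace $\sum_q(-1)^qq\,\mathrm{Tr}\,e^{-t\Delta_q}$ are computed in \cite{MP}. Twisting by $u$ multiplies each by $\tr u(\gamma)$. With $\lambda_k=j+r-k$, the term of $\gamma\neq1$ is a fixed non-zero multiple of
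$$\frac{\ell_\gamma e^{-r\ell_\gamma}\tr u(\gamma)}{n_\gamma\det(1-e^{-\ell_\gamma}m_\gamma)}\sum_k(-1)^k\tr\eta_k(m_\gamma)\frac{e^{-t\lambda_k^2-\ell_\gamma^2/4t}}{\sqrt{4\pi t}}.$$
The integral of the last fraction against $dt/t$ is $e^{-\lambda_k\ell_\gamma}/\ell_\gamma$. Termwise integration is valid because $\lambda_k>r$ and there are $O(e^{2r\ell})$ classes of length at most $\ell$.
\end{proof}

Now let $\Gamma$ be cubulated, with $b_1(\Gamma)>0$, and let $\sigma$ be a finite representation. Take $u=\sigma\otimes\chi$, with $\chi$ in the torus $\Hom(H_\Gamma,S^1)$. Then no $\Delta^i_\Gamma(V\otimes\sigma)$ has a zero on this torus, and
\begin{equation}\label{fourier}
\log|\tau_\Gamma(V\otimes\sigma)(\chi)|=\mathrm{const}+\sum a(\gamma)\tr\sigma(\gamma)\,\chi([\gamma]).
\end{equation}

\begin{lemma}\label{atoms}
The elements $\gamma\in\Gamma$ with $a(\gamma)\neq0$ and $[\gamma]\neq0$ are dense in $\widehat\Gamma$. For such a $\gamma$, let $\varphi$ be the indicator function of the preimage of its conjugacy class in a sufficiently large finite quotient. Then
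$$\sum_{[\gamma']=[\gamma]}a(\gamma')\varphi(\gamma')\neq0.$$
Consequently, the frequencies occurring in the Fourier series \eqref{fourier}, as $\sigma$ varies, do not lie in finitely many proper subspaces of $H_\Gamma\otimes\Q$.
\end{lemma}
\begin{proof}
The sum over $k$ in $a(\gamma)$ is the value of a non-zero regular function on a maximal torus of $\SO_{n+1}(\C)$. The product of its Weyl translates is a non-zero regular class function. By Borel density, this function does not vanish identically on any coset of a subgroup of finite index. Since the condition $[g]\neq0$ defines a dense open subset of $\widehat\Gamma$, the first assertion follows. The displayed sum tends to $a(\gamma)$, by (C3) and absolute convergence. The last assertion follows because $\varphi$ is a linear combination of characters of finite representations.
\end{proof}

\subsection{Novikov Rings}
For $\psi:G\to\R$, the Novikov ring consists of the formal sums $\sum c_gg$, with $c_g\in\Q$, having finitely many terms in each set $\{\psi\leq C\}$. A square matrix over $\Q G$ is \emph{$\psi$-invertible} if it is invertible over this ring. Truncating the inverse shows that this is an open condition on $\psi$. It is preserved by restriction of scalars to a subgroup of finite index.

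If $G$ is finitely generated and RFRS, then $\Q G$ embeds in the Linnell division ring $\mathcal D(G)$. The $L^2$-Betti numbers of $G$ are the dimensions of $H_*(G;\mathcal D(G))$. We use the following case of \cite[Theorem 5.2]{Kie}.

\begin{theorem}[Kielak]\label{kielak}
Let $G$ be finitely generated and RFRS, and let $J$ be a square matrix over $\Q G$ which is invertible over $\mathcal D(G)$. There are a subgroup $G'$ of finite index and an open set $O\subset H^1(G';\R)$ whose closure contains $H^1(G;\R)$, such that the restriction of $J$ to $G'$ is $\psi$-invertible for all $\psi\in O$.
\end{theorem}

\subsection{The Theorem of Xu}\label{goal}
A basic problem asks whether lattices in a Lie group of rank one are distinguished by their profinite completions; see \cite{Reid}. Stover \cite{Sto} showed that this fails in $\mathrm{PU}(n,1)$. In $\mathrm{PSL}_2(\C)$, some absolutely rigid lattices were found in \cite{BMRS}, and Liu \cite{Liu} proved rigidity among hyperbolic $3$-manifolds up to finite ambiguity. The ambiguity was removed this year; see also \cite{Hou,OC}.

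\begin{theorem}[\cite{Xu}, Theorem 1.2]
Two lattices in $\mathrm{PSL}_2(\C)$ with isomorphic profinite completions are isomorphic.
\end{theorem}

The arguments in dimension three depend on fibrations by surfaces. As far as we know, the problem has been open in each dimension $n\geq4$, even among standard arithmetic lattices. Our aim is the following.

\begin{theorem}\label{main}
Let $n\geq3$ be odd, let $\Gamma<\Isom(\mathbb H^n)$ be a cubulated cocompact lattice, and let $\Lambda$ be any cubulated group. For every isomorphism $\Phi:\widehat\Lambda\to\widehat\Gamma$ there is $g\in\widehat\Gamma$ with $g\Phi(\Lambda)g^{-1}=\Gamma$.
\end{theorem}

We regard $\Gamma$ and $\Lambda$ as two forms of one group $\cG$. We show in turn that they share their integral homology (\S2), a dense set of conjugacy classes (\S3), and, after conjugation, a rationally dense subgroup (\S4). In \S5 we deduce that they coincide.

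Comparing Alexander polynomials in a completed group algebra is due to Ueki \cite{Ueki}; see \cite{CMUY} for several variables. Using torsion to match periodic orbits is due to Liu \cite{Liu}, and torsion and closed geodesics are also used in \cite{OC}. In dimension three, the result of \S2 is due to Liu and Hanany \cite{Liu,Han}. Moving representations between forms through their $p$-adic completions is a method of \cite{BMRS}.

\begin{remark}
We do not treat even dimensions, non-uniform lattices, or lattices not known to be cubulated. In even dimensions the Euler characteristic is non-zero, so the torsion $\tau_\Gamma$ is not defined.
\end{remark}

\section{The Integral Homology}

From now on $\Gamma$ and $\Lambda$ are forms of $\cG$ as in Theorem \ref{main}. We may replace $\cG$ by an open subgroup; this is justified at the end of \S5. By (C1), we can therefore assume the following, which persists under further such replacements:
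\begin{itemize}
\item $\Gamma$ and $\Lambda$ are torsion-free and RFRS, $\Gamma<\SO_0(n,1)$, and $b:=b_1(\Gamma)\geq3$.
\item $\Gamma$ is a virtual retract of a right-angled Coxeter group $W$, and $\Gamma\subset[W,W]$.
\end{itemize}
The groups $H=H_\Gamma$ and $H'=H_\Lambda$ are two forms of $\widehat H\cong\widehat\Z^b$.

\begin{theorem}\label{regular}
We have $H=H'$.
\end{theorem}

The proof needs three lemmas. For a Laurent polynomial $f$ on $H$, let $S(f)\subset H\otimes\Q$ be the span of the differences of its exponents. By local rigidity \cite{Weil}, we have $H^1(\Gamma;\mathfrak{so}_{n+1})=0$, and we may conjugate $\Gamma$ into $\SO_{n+1}(\overline\Q)$. Call $f\in\overline\Q[H]$ a \emph{factor} if it is irreducible and divides some $\Delta_\Gamma^i(V\otimes\sigma)$, with $\sigma$ finite. The frequencies of $\log|f|$ lie in $S(f)$. So Lemma \ref{atoms} shows that
\begin{equation}\label{span}
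\text{the spaces $S(f)$ of finitely many factors $f$ span $H\otimes\Q$.}
\end{equation}
A \emph{$p$-adic character} is a continuous homomorphism $x:\widehat H\to\cO^\times$, for some $\cO\subset\overline\Q_p$.

\begin{lemma}\label{vanishing}
For every factor $f$ there is $0\neq g\in\overline\Q[H']$ with the following property. For almost all $p$, all embeddings $\overline\Q\subset\overline\Q_p$ and all $p$-adic characters $x$, if $f(x)=0$ then $g(x)=0$.
\end{lemma}
\begin{proof}
For almost all $p$, the inclusion $\Gamma\subset\SO_{n+1}(\overline\Q_p)$ is integral and extends to $\cG$. Its restriction to $\Lambda$ has $H^1(\Lambda;\mathfrak{so}_{n+1})=0$, since $H^1$ with $p$-adic coefficients depends only on $\cG$. By \cite{Weil}, its conjugacy class is Zariski open in $\Hom(\Lambda,\SO_{n+1})$. So it is conjugate to one of finitely many homomorphisms $\theta_l:\Lambda\to\SO_{n+1}(\overline\Q)$, which do not depend on $p$.

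Suppose that $f$ divides $\Delta^i_\Gamma(V\otimes\sigma)$. Choose a non-zero element in each of the ideals $\Fitt H^i(\Lambda;V\theta_l\otimes\sigma\otimes\overline\Q[H'])$ which is non-zero, and let $g$ be their product. By Proposition \ref{fitting}, the ideal belonging to the given embedding is non-zero, and it is killed by every $x$ which kills $f$.
\end{proof}

\begin{lemma}\label{binomial}
If $f$ is a factor with $\dim S(f)=1$, then $S(f)\cap H\subset H'$.
\end{lemma}
\begin{proof}
We have $f\doteq h-c$, with $h\in H$ primitive. Also $|c|\neq1$, because $f$ has no unitary zero. Group the terms of $g$ by cosets of $\widehat\Z h$. Characters of finite order which are trivial on $h$ separate these cosets. Hence each partial sum vanishes whenever $x(h)=c$.

It follows that $H'\cap\widehat\Z h\neq0$. This subgroup of $H'$ is saturated and has rank one, so it is generated by $\mu h$ for some $\mu\in\widehat\Z^\times$. A partial sum now gives a finite set of numbers $\beta_l\neq0$, in a number field $F\ni c$, such that for almost every prime $\mathfrak p$ we have $c^\mu=\beta_l$ in $F_{\mathfrak p}$ for some $l$.

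Let $A\subset F^\times$ be generated by $c$ and the $\beta_l$. The Kummer map from the absolute Galois group of the maximal cyclotomic extension of $F$ to $\Hom(A,\widehat\Z(1))$ has open image \cite{Rib}. By Chebotarev's theorem, each $\kappa$ in this image is, modulo any integer $M$, the $M$-th power residue symbol at infinitely many primes. So $\mu\kappa(c)=\kappa(\beta_l)$ for some $l$.

Thus an open group is covered by finitely many closed subgroups, and one of them must be open. For the corresponding $l$ we get $\mu\otimes c=1\otimes\beta_l$ in $\widehat\Z\otimes(A/\mathrm{torsion})$. As $c$ has infinite order, $\mu$ is rational. Hence $\mu=\pm1$.
\end{proof}

\begin{lemma}\label{ax}
If $f$ is a factor with $\dim S(f)\geq2$, then for almost all $p$ we have $S(f)\subset H'\otimes\Q$ inside $H_p:=\widehat H\otimes_{\widehat\Z}\Q_p$.
\end{lemma}
\begin{proof}
For large $p$, there is a $p$-adic character $x$ which is a smooth point of $f=0$. Let $E=\overline\Q_p$. For $z\in\Hom(H_p,E)$ near $0$, consider the exponential sums $f_x(z)=f(xe^z)$ and $g_x(z)=g(xe^z)$. By Lemma \ref{vanishing}, $g_x$ vanishes on the smooth germ $f_x=0$. Let $\mathcal M$ be the fraction field of $E[[z]]/(f_x)$, a power series ring in $b-1$ variables. Each $u\in H_p$ is a linear form in $z$, and it gives elements $u$ and $e^u$ of $\mathcal M$.

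The map $H_p\to\mathcal M$ is injective. Otherwise $f_x$ vanishes on a hyperplane $u=0$. By independence of exponentials, $H\cap\Q_pu=\Z h\neq0$ and $h-x(h)$ divides $f$, a contradiction.

Ax's theorem \cite[Theorem 3]{Ax} states that if power series $u_1,\dots,u_m$ without constant term are linearly independent over $\Q$, then the transcendence degree of $E(u_i,e^{u_i})$ is at least $m$ plus the rank of their Jacobian matrix. Apply it to a basis of $H+H'\subset H_p$. The rank is $b-1$, and the $u_i$ contribute at most $b$ to the transcendence degree. So the kernel of
$$E[H+H']\to\mathcal M,\qquad u\mapsto e^u,$$
is a prime of height at most one. Its generator $P$ divides $f_x\in E[H]$ and $g_x\in E[H']$. Therefore $S(P)\subset H'\otimes\Q$, and, after multiplication by a monomial, $P$ has exponents in a lattice containing $H$ with finite index. Its norm to $E[H]$ is divisible by the irreducible polynomial $f_x$. Hence $S(f)\subset S(P)$.
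\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Take factors as in \eqref{span}. Choose $p$ so large that the lemmas apply to them, and that their reductions over $\overline{\mathbb F}_p$ are irreducible with the same exponents. Then $H\otimes\Q=H'\otimes\Q$ in $H_p$. So there are $k\geq1$ and an injection $\alpha:H'\to H$ such that $\epsilon(h')=kh'-\alpha(h')\in\widehat H$ always has zero $p$-component. For a $p$-adic character $x$, we have
$$(x|_{H'})^k=(x\circ\alpha)(x\circ\epsilon),$$
and $x\circ\epsilon$ depends only on the reduction $\bar x$.

Let $f$ be one of our factors with $\dim S(f)\geq2$. In the torus $\Hom(H',\mathbb G_m)$, let $X$ be the image of $\{f=0\}$ under $\alpha^*$, and let $Z$ be the image of $\{g=0\}$ under the $k$-th power map. If $\bar x$ is a smooth point of $\{\bar f=0\}$, its residue disc is Zariski dense in $\{f=0\}$. So $(x\circ\epsilon)X$ is a component of $Z$. These points $x\circ\epsilon$ therefore lie in finitely many cosets of the stabilizer of $X$.

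Suppose $\alpha(h')\in S(f)$. Then $h'$ is trivial on the identity component of that stabilizer. So the homomorphism $\bar x\mapsto\bar x(\epsilon(h'))$ takes finitely many values on the smooth points of $\{\bar f=0\}$. These points generate $\Hom(H,\overline{\mathbb F}_p^\times)$, as the hypersurface is irreducible and is not a coset. The image of the homomorphism is then finitely generated and divisible, hence trivial. So $\epsilon(h')=0$, and $\alpha(h')\in H'$.

Together with Lemma \ref{binomial}, this shows that $H\cap H'$ has rank $b$. Both $\widehat H/H$ and $\widehat H/H'$ are torsion-free, so $H=H'$.
\end{proof}

\section{The ``Essential'' Conjugacy Classes}

In this section we construct a substitute for the periodic orbits of a pseudo-Anosov flow. By a \emph{virtual character} on a finite alphabet $\Sigma$ we mean a function $\nu(w)=\sum_in_i\tr R_i(w)$ on non-empty words. Here the $n_i$ are non-zero integers, and the $R_i$ are finitely many pairwise non-isomorphic, non-zero, irreducible complex representations of the free semigroup on $\Sigma$. If $\Sigma$ lies in a group, we use the same letter for a word and for its value.

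\begin{theorem}\label{essential}
After replacing $\cG$ by an open subgroup, there are a homomorphism $\psi:\cG\to\widehat\Z$ with $\psi(\Gamma)=\psi(\Lambda)=\Z$, finite sets $\Sigma\subset\Gamma$ and $\Sigma'\subset\Lambda$ on which $\psi=1$, and a virtual character $\nu$ on $\Sigma$, with the following properties. Call an element of $\Gamma$ \emph{essential} if it is conjugate to a word $w$ with $\nu(w)\neq0$.
\begin{enumerate}
\item[(i)] Every essential element is $\cG$-conjugate to a product of elements of $\Sigma'$.
\item[(ii)] The essential elements are dense in $\cG$.
\item[(iii)] For every open normal subgroup $N$, the classes of the essential elements of $\Gamma_N$ do not lie in finitely many proper subspaces of $H_1(\Gamma_N;\Q)$.
\end{enumerate}
\end{theorem}

We start by choosing $\psi$. All $L^2$-Betti numbers of $\Gamma$ vanish, because $n$ is odd. By (C2) and L\"uck's approximation theorem, so do those of $\Lambda$; see \cite{Lueck} for both facts.

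Let $G$ be either group, and take a finite based free resolution over $\Q G$. It is acyclic over $\mathcal D(G)$. So each basis can be partitioned as $\mathcal B_i'\sqcup\mathcal B_i''$ in such a way that the block $J_i$ of the differential from $\mathcal B'_i$ to $\mathcal B''_{i-1}$ is invertible over $\mathcal D(G)$. If a representation over a field makes all the $J_i$ invertible, then it is acyclic, and its torsion is the alternating product of their determinants \cite[Theorem 2.2]{Tur}.

Apply Theorem \ref{kielak} to $\bigoplus J_i$ for $\Gamma$. Then apply it to $\bigoplus J_i$ for the corresponding subgroup of $\Lambda$. Theorem \ref{regular} identifies the first cohomology groups, and $\psi$-invertibility is open. So, after shrinking $\cG$, we find $\psi$ with $\psi(\Gamma)=\psi(\Lambda)=\Z$ for which all the $J_i$ of both groups are $\psi$-invertible. We grade all group rings by $\psi$.

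\begin{lemma}\label{linear}
There are square matrices $A_\pm$ over $\Q G$, homogeneous of degree one, with the following property. Let $G'\leq G$ have finite index, let $\varrho$ be a complex representation of $G'$, and let $M=\mathrm{Ind}_{G'}^G(\varrho\otimes\C[H_{G'}])$. Then $\tau_{G'}(\varrho)$ is defined, and its expansion in increasing degrees is
\begin{equation}\label{novikov}
\tau_{G'}(\varrho)\doteq\exp\sum_{d\geq1}\frac1d\big(\tr M(A_+^d)-\tr M(A_-^d)\big).
\end{equation}
\end{lemma}
\begin{proof}
By Shapiro's lemma, it suffices to find, for each $\psi$-invertible $J$, a matrix $A$ of degree one with $\det M(J)\doteq\det(1-M(A))$ for all $M$. We may multiply $J$ by a group element, stabilize it, and apply elementary operations. By Higman's linearization trick, we may thus assume that $J=P_0+P_1$, with $P_i$ of degree $i$.

Write $J^{-1}=\sum K_i$, with $K_i$ of degree $i$, and put $A=-K_0P_1$. For $d\geq1$ we have $J\sum_{i\geq d}K_i=P_0K_d$. Multiplying by $J^{-1}$ and taking the part of degree $d$, we find
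$$K_d=K_0P_0K_d=-K_0P_1K_{d-1}=AK_{d-1}.$$
So the part of $J^{-1}P_1$ of degree $d$ is $-A^d$. Now $\tr M(J^{-1}P_1)$ is the logarithmic derivative of $\det M(J)$ with respect to the grading. The lowest part of $\det M(J)$ is a unit, since $J$ is $\psi$-invertible. The claim follows.
\end{proof}

Let $\Sigma_G$ be the union of the supports of the entries of $A_\pm$, and let $K=\ker(\psi|_G)$. For a word $w$ of length $d$ in $\Sigma_G$, let $\nu_G(w)$ be the sum of the coefficients in $\tr A_+^d-\tr A_-^d\in\Q G$ of the $K$-conjugates of $w$.

\begin{lemma}\label{transfer}
The function $\nu_G$ is a virtual character. The sum of the coefficients of all $G$-conjugates of $w$ is a positive multiple of $\nu_G(w)$.
\end{lemma}
\begin{proof}
Let $A=\sum A_ss$ be one of $A_\pm$, with rational matrices $A_s$, and let $w=s_1\cdots s_d$. Suppose that $s_1'\cdots s_d'=k_0^{-1}wk_0$, with $s_i'\in\Sigma_G$ and $k_0\in K$. Then $k_0$ is unique, because $C_G(w)$ is cyclic. Moreover $s_i'=k_{i-1}^{-1}s_ik_i$ for unique $k_i\in K$ with $k_d=k_0$.

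Paths labelled by $\Sigma_G$ are uniform quasigeodesics, since $\psi$ increases by one at each step. The two periodic paths in question have the same endpoints at infinity. By the Morse lemma, the $k_i$ lie in a finite set $K_*$ independent of $w$. So the contribution of $A$ is $\tr R(s_1)\cdots R(s_d)$, where $R(s)=(A_{k^{-1}sk'})_{k,k'\in K_*}$. Passing to composition factors proves the first assertion. For the second, the $G$-class of $w$ is the union of the $K$-classes of its cyclic permutations, and $\nu_G$ is constant on these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{essential}]
Take $\Sigma=\Sigma_\Gamma$, $\Sigma'=\Sigma_\Lambda$ and $\nu=\nu_\Gamma$.

(i) Let $\sigma$ be finite. Since $H=H'$, Proposition \ref{fitting} says that the Fitting ideals for $\Gamma$ and $\Lambda$ agree at all maximal ideals of $\cO[H]$ containing $p$. A given irreducible Laurent polynomial lies in such a maximal ideal when $p$ is large. Therefore $\tau_\Gamma(\sigma)\doteq\tau_\Lambda(\sigma)$.

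Compare the terms of degree $d$ in the logarithms of \eqref{novikov}, for all $\sigma$. We get an equality between two finite linear combinations of conjugacy classes of $\cG$. By (C3), distinct classes of $\Gamma$ remain distinct in $\cG$. So each essential class also occurs on the side of $\Lambda$.

(ii) Suppose not. Choose $\gamma$ and $\varphi=\sum c_l\tr\sigma_l$ as in Lemma \ref{atoms}, with $\varphi$ vanishing on all essential elements. Put $\tau_l=\tau_\Gamma(V\otimes\sigma_l)$, normalized so that \eqref{novikov} is an equality. Then $\sum c_l\log\tau_l=0$ as a formal series. Differentiating and taking residues, we get $\sum c_l\operatorname{div}\tau_l=0$. So $\sum c_l\log|\tau_l|$ is constant on the unitary torus. But its Fourier coefficient at $[\gamma]$ is non-zero, by \eqref{fourier}.

(iii) Suppose that the classes lie in the union of the kernels of non-zero rational linear forms $\xi_1,\dots,\xi_k$. Let $\partial$ be the product of the derivations $h\mapsto\xi_i(h)h$. By \eqref{novikov}, the rational function $\partial\log\tau_{\Gamma_N}(V\otimes\sigma)$ vanishes for all finite $\sigma$, with the same normalization as before. On the unitary torus, $\partial$ is a constant multiple of a real differential operator. So it also kills $\log|\tau_{\Gamma_N}(V\otimes\sigma)|$. All frequencies then lie in $\bigcup\ker\xi_i$, contrary to Lemma \ref{atoms} for $\Gamma_N$.
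\end{proof}

\section{From Conjugacy Classes to a Common Subgroup}

The conjugating element in Theorem \ref{essential}(i) depends on the essential element. We now find a single one that works for a large subgroup.

\begin{theorem}\label{common}
There is $g\in\cG$ such that $\Gamma\cap g\Lambda g^{-1}$ is rationally dense in $\Gamma$.
\end{theorem}

Our first lemma uses words of minimal rank, a standard device in the theory of rational series \cite{BR}.

\begin{lemma}\label{pumping}
There is a set $E$ of essential elements which generates a rationally dense subgroup of $\Gamma$, and such that, for all $x,y\in E$, the element $xy^m$ is essential for all sufficiently divisible $m>0$.
\end{lemma}
\begin{proof}
Write $\nu=\sum n_i\tr R_i$, and let $\mathcal S_i=\{w:R_i(w)\neq0\}$. By Burnside's theorem, the tuples $(R_i(w))_i$ span the product of the full matrix algebras. In particular, any two words $v,v'\in\mathcal S_i$ can be joined to a word $vwv'\in\mathcal S_i$. Also, for $v\in\mathcal S_i$ there is $w$ with $\nu(vw)\neq0$.

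For each $i$ such that $\mathcal S_i$ is maximal under inclusion, choose $e=e_i\in\mathcal S_i$ minimizing $\sum_l\operatorname{rank}R_l(e)$. A word of $\mathcal S_i$ containing $e$ then has the same rank as $e$ in every $R_l$. By joining, we see that $R_l(e)\neq0$ implies $\mathcal S_i\subset\mathcal S_l$, and so $\mathcal S_i=\mathcal S_l$. Let $E_i$ be the set of words beginning with $e$ on which $\nu\neq0$, and let $D_i\leq\Gamma$ be the subgroup they generate.

If $y\in E_i$, then some $R_l(y)$ is not nilpotent. So $R_l(ye)\neq0$, and $ye\in\mathcal S_i$. Therefore each $R_l(y)$ restricts to an automorphism of the image of $R_l(e)$. For $x,y\in E_i$, the number $\nu(xy^m)$ is computed by traces on these images. Reduce to a finite field in which $\nu(x)$ stays non-zero and the automorphisms stay invertible. This shows that $\nu(xy^m)\neq0$ for sufficiently divisible $m$.

Next, we claim that every word $v$ with $\nu(v)\neq0$ has a power conjugate into some $D_i$. Some $R_l(v)$ is not nilpotent, so all powers of $v$ lie in one maximal $\mathcal S_i$. Fix $d$ larger than all the dimensions. There are $u,u'$ with $\nu(e_iuv^du')\neq0$. For $k\geq d$, the sequence $\nu(e_iuv^ku')$ satisfies a linear recurrence with non-zero characteristic roots. So it is non-zero for some $k>d$, and $u'^{-1}v^{k-d}u'\in D_i$.

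Let $N$ be open and normal. By the claim, the classes of essential elements in $H_1(\Gamma_N;\Q)$ lie in the finitely many $\Gamma$-translates of the spans of the $D_i\cap N$. By Theorem \ref{essential}(iii), one of these spans is the whole space. A single $i$ works for a cofinal family of $N$, and we take $E=E_i$.
\end{proof}

\begin{lemma}\label{overlap}
Let $G$ be torsion-free and cubulated. Let $x,y\in\widehat G$ be conjugate to $a,b\in G$, with $[a],[b]$ linearly independent. Fix quasigeodesic constants. There is $C$ such that, for sufficiently divisible $m$, the following holds. If $\lambda\in G$ is conjugate to $xy^m$, then every $\lambda$-invariant quasigeodesic line passes within $C$ of both $h$ and $hb^m$, for some $h\in G$.
\end{lemma}
\begin{proof}
Let $m,M$ be multiples of the integer $m_0$ in (C4), and let $K$ be the normal closure of $a^M$ and $b^m$. The element $(xy^m)^M$ is trivial in all finite quotients of the residually finite group $G/K$. So $\lambda^M\in K$.

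Apply (C4)(b) to a geodesic from a point $q$ of the line to $\lambda^Mq$. If the conclusion fails, then the line passes uniformly near a pair $h,ha^M$ for arbitrarily large $M$. Then a power of $\lambda$ is conjugate to a power of $a$. This is impossible, since $[\lambda]=[a]+m[b]$.
\end{proof}

\begin{lemma}\label{link}
If $x,y\in E$ have linearly independent classes in $H$, then they have a common fixed point in $\cG/\Lambda$.
\end{lemma}
\begin{proof}
By Theorem \ref{essential}(i), $x$ is conjugate into $\Lambda$, and $y=fbf^{-1}$ with $b\in\Lambda$ and $f\in\cG$. For $m$ a large factorial, $xy^m$ is conjugate to a word $\lambda_m$ in $\Sigma'$. Its length is $\psi(x)+m\psi(b)$.

The periodic path labelled by $\lambda_m$ passes near $h$ and $hb^m$, by Lemma \ref{overlap}. As $\psi$ increases by one at each step, this part of the path is a full period up to a bounded error. So $\lambda_m$ is conjugate to $ub^m$ with $u\in\Lambda$ of bounded length. Pass to a subsequence along which $u$ is constant. By compactness of $\cG$, we may also assume that
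$$xy^m=g_m\,ub^m\,g_m^{-1},\qquad g_m\to g.$$
Since $m\to0$ in $\widehat\Z$, we obtain $x=gug^{-1}$.

Let $U$ be an open subgroup containing $x$, with normal core $N$. Choose $f_0\in\Lambda\cap Nf$, $g_0\in\Lambda\cap Ng$, and $k\geq1$ with $y^k\in N$. Then $y^k$ is $U$-conjugate to $f_0b^kf_0^{-1}$. For large $m$, the element $xy^m$ is $U$-conjugate to $\lambda=g_0ub^mg_0^{-1}\in\Lambda_U$.

By the above, $\lambda$ preserves a uniform quasigeodesic which, up to bounded error, is a concatenation of segments of the cosets $\lambda^ig_0\langle b\rangle$, each consisting of $m$ periods. Lemma \ref{overlap}, applied in $\Lambda_U$ to $x$ and $y^k$, shows that this line also follows a coset $vf_0\langle b\rangle$, with $v\in\Lambda_U$, for $m$ periods. For large $m$, malnormality forces $\lambda^ig_0\in vf_0C_\Lambda(b)$ for some $i$. Hence $g\in UfC_{\cG}(b)$.

As $U$ was arbitrary, compactness gives $x^\alpha g\in fC_{\cG}(b)$ for some $\alpha\in\widehat\Z$. The point $x^\alpha g\Lambda$ is fixed by both $x$ and $y$.
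\end{proof}

\begin{proof}[Proof of Theorem \ref{common}]
Since $b_1(\Gamma)\geq3$, there are $x_1,x_2,x_3\in E$ with independent classes. By Lemmas \ref{link} and \ref{triangle}, they fix a common point $g\Lambda$. Any $z\in E$ has $[z]\neq0$, because $\psi(z)>0$. So $[z]$ forms an independent triple with two of the $[x_i]$. The same two lemmas show that $z$ fixes $g\Lambda$. Thus $E\subset g\Lambda g^{-1}$.
\end{proof}

\section{The Rigidity Theorem}

After conjugating $\Lambda$, we may assume that $D=\Gamma\cap\Lambda$ is rationally dense in both groups. We use the Coxeter group $W\supset\Gamma$ to extend the inclusion $D\to\Gamma$ to a subgroup of finite index in $\Lambda$.

Let $s_1,\dots,s_d$ be the generators of $W$. Take an indeterminate $t_{ij}=t_{ji}$ for each non-commuting pair, and write $\mathbf t$ for this family. Let $B$ be the symmetric matrix with $B_{ii}=2$, with $B_{ij}=-t_{ij}$ for non-commuting pairs, and with zeros elsewhere. Define the group
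$$\mathrm O(W)=\{g=1+XB\ :\ X\in M_d(\Q[\mathbf t]),\ g^{\mathsf T}Bg=B\}.$$
The rule $s_i\mapsto1-E_{ii}B$ defines $\rho:W\to\mathrm O(W)$. It is faithful, since $t_{ij}=2$ gives the Tits representation. As $\Gamma\subset[W,W]$, we have $\rho(\Gamma)\equiv1\pmod{\mathbf t}$. The following is proved in Appendix A.

\begin{proposition}\label{coxeter}
Let $L\leq\mathrm O(W)$ be finitely generated, with $L\equiv1\pmod{\mathbf t}$. If $L\cap\rho(W)$ is rationally dense in $L$, then it has finite index in $L$.
\end{proposition}

\begin{lemma}\label{extend}
There is a homomorphism $\theta:\Lambda\to\mathrm O(W)$ with $\theta|_D=\rho|_D$ and $\theta(\Lambda)\equiv1\pmod{\mathbf t}$.
\end{lemma}
\begin{proof}
Embed $F=\Q(\mathbf t)$ in $\R$ so that $B$ is positive definite. Let $\mathcal A$ be the $F$-span of $\rho(D)$. It is an algebra stable under the adjoint for $B$, so its trace form is non-degenerate. By \eqref{nakayama} and Krull's intersection theorem over $\Q[\mathbf t]_{(\mathbf t)}$, it contains $\rho(\Gamma)$.

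Let $\mathbf c$ be a point with algebraically independent coordinates in some $\cO$. The specialization $\rho_{\mathbf c}$ of $\rho|_\Gamma$ extends to $\cG$. Restrict it to $\Lambda$, and apply any embedding $\iota:\cO\to\C$ sending $\mathbf c$ to $\mathbf t$. We obtain a representation $\theta_\iota:\Lambda\to\mathcal A\otimes_F\C$ which equals $\rho$ on $D$.

If $\lambda\in\Lambda$ is $\cG$-conjugate to $\gamma\in\Gamma$, then $\tr\theta_\iota(\lambda)=\tr\rho(\gamma)$. Such $\lambda$ are dense in $\cG$, by Theorem \ref{essential}. By Lemma \ref{characters}, the character of $\theta_\iota$ does not depend on $p$, $\mathbf c$ or $\iota$. Its values are then fixed by $\mathrm{Aut}(\C/F)$, so they lie in $F$. The traces $\tr\theta_\iota(\lambda\delta)$, for $\delta\in D$, determine $\theta_\iota(\lambda)$. Thus all the $\theta_\iota$ are equal to one homomorphism $\theta:\Lambda\to\mathrm{GL}_d(F)$, whose specialization at every such $\mathbf c$ is $\rho_{\mathbf c}|_\Lambda$.

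By continuity, $\theta(\lambda)$ preserves $B$, and $(\theta(\lambda)-1)B^{-1}$ is integral at every such $\mathbf c$, for every $p$. A rational function with this property is a polynomial. Indeed, a non-constant denominator has an algebraic zero at which the numerator does not vanish, and that zero is integral at some $p$. So $\theta(\lambda)\in\mathrm O(W)$. Letting $\mathbf c\to0$ gives $\theta(\lambda)\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{coxeter}, $\theta$ maps a subgroup of finite index into $\rho(W)$. Compose with a virtual retraction of $W$ onto $\Gamma$. We obtain an open subgroup $U$ and a homomorphism $h:\Lambda_U\to\Gamma$ which is the identity on $D\cap U$. Extend it continuously to $h:U\to\cG$.

Let $N$ be open and normal in $\cG$, and choose an open normal subgroup $N'\subset N\cap h^{-1}(N)$. The inclusion and $h$ induce two maps
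$$N'^{\,\mathrm{ab}}\otimes_{\widehat\Z}\Q_p\to N^{\mathrm{ab}}\otimes_{\widehat\Z}\Q_p.$$
They agree, since $D$ is rationally dense, and the first is surjective. By equivariance, $g$ and $h(g)$ act in the same way on the target, for all $g\in U$. Lemma \ref{faithful} gives $h(g)=g$. Therefore $\Lambda_U\subset\Gamma_U$.

By (C2), $H^n(\Lambda_U;\mathbb F_2)\cong H^n(\Gamma_U;\mathbb F_2)\neq0$. So $\Lambda_U\backslash\mathbb H^n$ is compact, and $\Lambda_U$ has finite index in $\Gamma_U$. Being dense, it equals $\Gamma_U$.

Finally, let $\Gamma$, $\Lambda$ and $\cG$ denote the original groups again. We have shown that, after conjugation, $\Gamma_N=\Lambda_N$ for all small open normal subgroups $N$. Since $\cG=\Gamma N=\Lambda N$, Lemma \ref{triangle}(1) shows that the normalizer of $\Gamma_N$ in $\cG$ equals $\Gamma$, and also equals $\Lambda$. Hence $\Gamma=\Lambda$.
\end{proof}

\appendix
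\section{Coxeter Groups over Polynomial Rings}

Here we prove Proposition \ref{coxeter}. We identify $W$ with $\rho(W)$. As in Serre's treatment of $\mathrm{SL}_2(k[t])$ in \cite{Ser}, we use the tree at infinity.

\begin{proof}[Proof of Proposition \ref{coxeter}]
We argue by induction on the number of indeterminates. If there are none, then $L=1$. Otherwise, say that $t=t_{12}$ occurs. Setting $t=0$ defines $\pi:\mathrm O(W)\to\mathrm O(W')$, where $W'$ is the quotient of $W$ in which $s_1$ and $s_2$ commute. By induction, after passing to a subgroup of finite index, $L$ lies in $G=\pi^{-1}(W')$.

\smallskip
\emph{Step 1: parabolic elements.} For $i=1,2$, let $V_i$ be the span of the basis vectors $e_j$ with $j\neq i$, and let $W_i$ be generated by the $s_j$ with $j\neq i$. Call a matrix \emph{$i$-parabolic} if it preserves $V_i$ and acts on it by a matrix not involving $t$. We claim that an $i$-parabolic $g\in G$ lies in $W_i$.

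Such a $g$ acts by a sign on the line $V_i^\perp$. If the sign were $-1$, the $(i,i)$ entry of $(g-1)B^{-1}$ would be $-2\det(B|_{V_i})/\det B$. This is not a polynomial, since the denominator has degree two in $t$ and the numerator does not involve $t$. So $g$, and hence $\pi(g)\in W'$, fixes the $i$-th coordinate function. By \cite[\S5.13]{Hum}, $\pi(g)=\pi(w)$ for some $w\in W_i$. Now $g$ and $w$ agree on $V_i$ and on $V_i^\perp$, which proves the claim.

\smallskip
\emph{Step 2: a tree.} Let $F_0$ be the field generated by the other indeterminates. Let $\cL_i$ be the $F_0[[1/t]]$-lattice spanned by $e_i/t$ and the $e_j$ with $j\neq i$. It is self-dual. Its reduction is the sum of a hyperbolic plane and the form $B$ on $\langle e_3,\dots,e_d\rangle$. The latter is anisotropic over $F_0$, being definite in a real embedding. So $B$ has Witt index one over $F_0((1/t))$.

By \cite{BT}, the self-dual lattices are therefore the vertices of a tree $T$, two of them being adjacent when their intersection has colength one. In particular, $\cL_1$ and $\cL_2$ span an edge. As $W_i$ fixes $\cL_i$ and $W=\langle W_1,W_2\rangle$, the $W$-translates of this edge form a subtree $Y$.

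The vectors of $\cL_i$ with coordinates in $F_0[t]$ are the $F_0$-combinations of the $e_j$ with $j\neq i$. So, by Step 1, the stabilizer of $\cL_i$ in $G$ is $W_i$. Also, no $g\in G$ takes $\cL_1$ to $\cL_2$: it would take $V_1$ to $V_2$, whereas $g$ is diagonal at $\mathbf t=0$. Consequently, $gY$ meets $Y$ only if $g\in W$. Collapse each $G$-translate of $Y$ to a point, and subdivide the remaining edges. We obtain a $G$-tree $\overline T$ in which the vertex $[Y]$ has stabilizer $W$.

\smallskip
\emph{Step 3: $L$ fixes a vertex of $\overline T$.} An edge stabilizer in $L$ has the form $L\cap\mathcal E$, where $\mathcal E$ is the finite-dimensional $F_0$-algebra of matrices over $F_0[t]$ preserving two given lattices. An element of $L$ outside $\mathcal E$ is separated from $\mathcal E$ by an $F_0$-linear form on the matrices modulo some $t^k$. Reducing the coefficients to a suitable finite field, we see that edge stabilizers are separable in $L$.

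Suppose that $\lambda\in L$ is hyperbolic on $\overline T$. Its axis has finitely many pairs of consecutive edges modulo $\lambda$. By separability, there is a normal subgroup $L'$ of finite index such that the axis immerses in $L'\backslash\overline T$. This graph then contains a cycle. The surjection $H_1(L';\Q)\to H_1(L'\backslash\overline T;\Q)\neq0$ kills $L'\cap W$, which contradicts rational density. So every element of $L$ is elliptic, and the finitely generated group $L$ fixes a vertex \cite{Ser}.

\smallskip
\emph{Step 4.} If this vertex is $[Y]$, then $L\subset W$. Otherwise $L\cap W$ fixes an edge issuing from $[Y]$, and hence a vertex of $Y$. After conjugating by an element of $W$, we have $L\cap W\subset W_i$ for some $i$. The $i$-parabolic matrices form a $\Q$-subspace which is closed in the $(\mathbf t)$-adic topology. Since $L\equiv1\pmod{\mathbf t}$, equation \eqref{nakayama} shows that all elements of $L$ are $i$-parabolic. By Step 1, $L\subset W$.
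\end{proof}

\section{An Application to Hyperbolic Manifolds}

A cocompact lattice in $\Isom(\mathbb H^n)$ is \emph{standard arithmetic} if it is commensurable with the group of integral isometries of a quadratic form over a totally real field, of signature $(n,1)$ at one real place and definite at the others. Such lattices are cubulated \cite{BHW}. So are cocompact reflection groups \cite{NR}, and all cocompact lattices with a quasiconvex hierarchy \cite{Wise}.

\begin{theorem}
Let $M$ and $M'$ be closed hyperbolic manifolds with cubulated fundamental groups, for instance standard arithmetic ones. Assume that $\dim M\geq3$ is odd.
\begin{enumerate}
\item If $\pi_1M$ and $\pi_1M'$ have the same finite quotients, then $M$ and $M'$ are isometric.
\item The natural map $\Isom(M)\to\Out(\widehat{\pi_1M})$ is an isomorphism. In particular, $\Out(\widehat{\pi_1M})$ is finite.
\end{enumerate}
\end{theorem}
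\begin{proof}
Finitely generated groups with the same finite quotients have isomorphic profinite completions \cite{DFPR}. So (1) follows from Theorem \ref{main} and Mostow rigidity.

For (2), Mostow rigidity identifies $\Isom(M)$ with $\Out(\pi_1M)$. The map from this group to $\Out(\widehat{\pi_1M})$ is surjective by Theorem \ref{main}. It is injective because $\pi_1M$ is its own normalizer in its completion, as we saw at the end of \S5.
\end{proof}

\end{document}
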